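\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}

\title{There are no geodesic crossroads and no $5$-stars\\ in the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
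\maketitle

\begin{abstract}
We prove that at most two germs of geodesics pass through any point of the Brownian sphere, and that two such germs always share one of their halves. This strengthens the absence of geodesic hubs, and shows that two geodesics cannot meet at a single interior point. We also prove that no point is the endpoint of five disjoint geodesics, which answers a question of Miller--Qian and Le Gall. Hubs and single-point intersections are ruled out in $\gamma$-Liouville quantum gravity for every $\gamma\in(0,2)$.
\end{abstract}

\section{Introduction}

The Brownian sphere $(\cS,D)$ is the random metric space that describes large uniform planar maps \cite{LG13,Mie}. In this work, we determine how many geodesics can pass through one of its points, and how many can start from it.

An \textbf{arm} at a point $x$ is the germ of a geodesic started from $x$. In the spaces considered here, distinct arms are disjoint near $x$, apart from $x$ itself. Two arms are \textbf{aligned} if their concatenation is a geodesic near $x$. The point $x$ is a \textbf{$k^+$-star} if it has at least $k$ arms, and a \textbf{$k^+$-hub} if it has $k$ pairwise aligned arms. Mourichoux \cite{Mou} proved that the Brownian sphere has no $3^+$-hub. Our first result describes all the possible alignments.

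\begin{theorem}\label{aligned}
Almost surely, every point of the Brownian sphere has at most two pairs of aligned arms. If it has two, then these pairs have an arm in common.
\end{theorem}

A $3^+$-hub has three aligned pairs, so this contains the main theorem of \cite{Mou}. It also shows that two geodesics whose interiors meet must share a segment, which was left open there. The statement is optimal, since two aligned pairs occur wherever two geodesics to the same point merge. Our second result needs no alignment at all.

\begin{theorem}\label{stars}
Almost surely, there is no $5^+$-star in the Brownian sphere.
\end{theorem}

Geodesic stars were introduced by Miermont \cite{Mie}. Miller and Qian \cite{MQ} proved that there is no $6^+$-star, and that $k^+$-stars have dimension at most $5-k$ for $k\leq5$. Le Gall \cite{LG22} obtained the matching lower bound for $k\leq4$. Both papers ask whether $5^+$-stars exist. By Theorem \ref{stars}, the largest number of arms at a point is exactly four.

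We view the Brownian sphere as a Liouville quantum gravity (LQG) surface with parameter $\gamma=\sqrt{8/3}$. Part of the argument works for every $\gamma$.

\begin{theorem}\label{lqg}
Let $\gamma\in(0,2)$. Almost surely, the $\gamma$-LQG metric of a whole-plane Gaussian free field has no $3^+$-hub, and any two pairs of aligned arms at the same point have an arm in common.
\end{theorem}

The absence of hubs in LQG was predicted by Blanc, Curien and Kahn \cite{BCK}, who introduced hubs. For general $\gamma$, we do not rule out an arm that is aligned with three others.

We rely on the strong confluence of geodesics, due to Miller and Qian \cite{MQ} for the Brownian sphere and to Bhatia and Kavvadias \cite{BK} for LQG. Steering geodesics by adding bump functions to the field is an idea from \cite{GM}, also used in \cite{BK}. Using a bump function to break a tie between two routes goes back to the proof of uniqueness of geodesics in \cite{MQ2}. The main steps are the following.

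\begin{itemize}[label=\textbullet]
\item We show that any weighted planar graph can be planted in the metric, at most scales around any point, at a bounded cost in probability.
\item A hub or a crossing can then be destroyed at an arbitrarily small scale, in such a way that the place of the surgery can be recovered. This forces their probability to vanish.
\item We prove that the expected number of macroscopic $5^+$-stars is finite. The snake gives a sharp estimate for five geodesics to a \emph{typical} point. The difficulty is that typical points near a star need not inherit its arms, because of near-ties between routes. We show that most scales have no such ties.
\item Finally, we plant a graph that turns one $5^+$-star into two. Since this can be done at arbitrarily small scales, it contradicts the previous step unless there is no $5^+$-star.
\end{itemize}

Section 2 gathers the tools that we need, and Section 3 constructs the surgery. Theorems \ref{aligned} and \ref{lqg} are proved in Section 4, and Theorem \ref{stars} in Section 5.

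\section{Preliminaries}

We write $B(z,r)$ for open Euclidean discs and $\T$ for the unit circle. If $U$ is a disc, $\lambda U$ is the concentric disc with $\lambda$ times its radius. All $\sigma$-fields are completed, and random points and paths are chosen by measurable selection.

\subsection{The LQG metric}

Let $h$ be a whole-plane Gaussian free field with circle averages $h_r(z)$, normalized by $h_1(0)=0$. The $\gamma$-LQG metric $D=D_h$ \cite{DDDF,GM} is a boundedly compact length metric that induces the usual topology of $\C$. Set $Q=2/\gamma+\gamma/2>2$ and $\xi=\gamma/d_\gamma$, where $d_\gamma$ is the dimension of this metric, so that $d_{\sqrt{8/3}}=4$. We write $|\pi|$ for the $D$-length of a path. The metric has the following properties.
\begin{itemize}[label=\textbullet]
\item The lengths of paths in an open set are determined by the restriction of $h$ to this set.
\item For every continuous $f$, the $D_{h+f}$-length of $\pi$ is $|\pi|_f=\int_\pi e^{\xi f}$, where we integrate against $D$-length.
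\item For fixed $z$ and $r$, the field $h'=h(z+r\,\cdot)-h_r(z)$ has the law of $h$, and $D_h(z+ru,z+rv)=r^{\xi Q}e^{\xi h_r(z)}D_{h'}(u,v)$.
\end{itemize}
Let $D(u,v;V)$ be the infimum of the lengths of the paths from $u$ to $v$ in $V$. A path that attains it is a \textbf{$V$-geodesic}. By \cite[Lemma 3.20]{DFGPS}, there is $\chi>0$ such that almost surely, for all close enough $u,v$ in any given compact set,
\begin{equation}\label{holder}
D\big(u,v;B(u,2|u-v|)\big)\leq|u-v|^\chi.
\end{equation}
Two fixed points are almost surely joined by a unique geodesic \cite[Theorem 1.2]{MQ2}. The next statement is \cite[Propositions 5 and 6]{BK}, which extend \cite[Theorems 1.3 and 1.7]{MQ}.

\begin{proposition}\label{confluence}
Almost surely, the following holds for every geodesic $\eta:[0,T]\to\C$ and all $0<s<t<T$. The only geodesic from $\eta(s)$ to $\eta(t)$ is $\eta|_{[s,t]}$. For every $\eps>0$, every geodesic whose endpoints are close enough to $\eta(s)$ and $\eta(t)$ contains $\eta([s+\eps,t-\eps])$.
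\end{proposition}

In particular, two geodesics from $x$ that meet arbitrarily close to $x$ define the same arm.

\subsection{The Brownian sphere}\label{sphere}

We use the construction of $\cS$ under the Brownian snake excursion measure $\N_0$, for which we refer to \cite[Section 2]{LG22}. By scaling, it is enough to prove our theorems under $\N_0$. Let $\widehat W$ be the label process, $W_*$ its minimum, and $\mathbf p$ the projection from the time interval onto $\cS$. The point $x_0=\mathbf p(0)$ and the point $x_*$ of minimal label are distributed as two independent uniform points, and $D(x_*,\mathbf p(s))=\widehat W_s-W_*$. We need four facts.

\begin{enumerate}[label=(B\arabic*)]
\item Every geodesic to $x_*$ is a simple geodesic \cite{LG10}. This means that it starts from some time $s$ and visits, for each lower label, the first time after $s$ in cyclic order with this label. These geodesics form the tree coded by $\widehat W$ \cite{LG07}. This tree is binary, because the local minima of $\widehat W$ are distinct \cite{LGP}.

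\item If a path from $x_0$ to $\mathbf p(s)$ stays at distance at least $t$ from $x_*$, then the labels on the ancestral line of $s$ are at least $W_*+t$ \cite[Proposition 3.1]{LG10}.

\item For $y<0$, we have $\N_0(W_*\leq y)=3/(2y^2)$. Given the exit measure $\mathcal Z_y$, the excursions of the snake below $y$, shifted to start from $0$, form a Poisson measure with intensity $\mathcal Z_y\N_0$ (see \cite[Section 2.3]{LG22}).

\item Up to multiplicative constants, $(\cS,D,x_*,x_0)$ is the doubly marked quantum sphere with $\gamma=\sqrt{8/3}$, equipped with its LQG metric \cite{MS,GM}.
\end{enumerate}

We use (B4) through the Bessel construction of the quantum sphere \cite[Section 4.5]{DMS}. The event that its radial process reaches a level $a$ has finite positive measure. Conditionally on this event, we embed the sphere with $x_*=0$, $x_0=\infty$, and the first passage at level $a$ on $\T$. The field in the unit disc then has the law of $h-\gamma\log|\cdot|+a$.

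As $a\to-\infty$, these discs exhaust $\cS\setminus\{x_0\}$. Away from $0$, the logarithm is locally a Cameron--Martin shift. Therefore, a local configuration that almost surely does not occur for $D_h$ does not occur in $\cS\setminus\{x_*,x_0\}$. Resampling the marked points removes the two exceptions.

\subsection{Near-independence across scales}

Set $r_n=10^{-n}$. Let $S_0$ be a half-open square of side $1/100$ centered at $0$, and split it into $10^{2n}$ equal squares, said to be of generation $n$. For $z\in S_0$, let $z_n$ be the center of the square of generation $n$ that contains $z$, and set
\[B_n=B(z_n,r_n),\qquad A_n=\{r_n/2<|u-z_n|<2r_n\},\qquad \fc_n=r_n^{\xi Q}e^{\xi h_{r_n}(z_n)},\]
\[h^{(n)}=h(z_n+r_n\,\cdot)-h_{r_n}(z_n),\qquad A_{i,j}=(2.4B_i)\setminus(0.45\overline B_j)\quad\text{for }i\leq j.\]
An event is \textbf{supported on $[i,j]$} if it is determined by the restriction of $h$ to $A_{i,j}$, modulo additive constants.

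\begin{lemma}\label{product}
There are numbers $p_g\in(1,5)$, $g\geq1$, tending to $1$, with the following property. Fix $z$, and let $E_1,\dots,E_N$ be supported on integer intervals at mutual distance at least $g$. Then
\[\P\Big(\bigcap_kE_k\Big)\leq\prod_k\P(E_k)^{1/p_g}.\]
\end{lemma}

\begin{proof}
Order the intervals, and note that $A_{i,j}\subset\{0.4r_j<|u-z|<2.5r_i\}$. Expand $h$ in Fourier series on the circles centered at $z$. As functions of the logarithm of the radius, the modes are independent. The constant mode has independent increments, and the modes of frequency $l\geq1$ are stationary Ornstein--Uhlenbeck processes of rate $l$.

Let $X_k$ be a linear functional of the field modulo constants in the $k$-th annulus. By the Markov property, the correlation of $X_k$ and $X_{k'}$ is at most $\rho^{|k-k'|}$, where $\rho=6.25\cdot10^{-g}$. Hence $\operatorname{Var}(\sum X_k)\leq p_g\sum\operatorname{Var}(X_k)$, with $p_g=(1+\rho)/(1-\rho)$. For Gaussian vectors, this condition implies $\E\prod F_k\leq\prod\|F_k\|_{p_g}$ for nonnegative functions $F_k$ of the respective vectors \cite[Theorem 1]{CDP}. We conclude by martingale convergence.
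\end{proof}

\begin{corollary}\label{most}
For all $\tau>0$ and $m\geq1$, there is $\eps>0$ with the following property. If each $E_k$ is supported on $[mk+1,mk+m]$ and has probability at most $\eps$, then
\[\P(\text{at least $\tau N$ of the events $E_0,\dots,E_{N-1}$ occur})\leq10^{-3mN}.\]
If $E_k$ depends on $z$ only through $z_{mk+m}$, then almost surely, for all large $N$ and all $z\in S_0$, fewer than $\tau N$ of these events occur.
\end{corollary}

\begin{proof}
The probability is at most $2^N\eps^{\tau N/5}$. For the second claim, sum over the $10^{2mN}$ squares of generation $mN$ and use the Borel--Cantelli lemma.
\end{proof}

\subsection{Good scales}

We first work at scale $0$. Set
\[\delta=\tfrac1{10}D\big(\T,\{|u|\notin(3/4,3/2)\}\big),\qquad w=\sup_{u,v\in\T}D(u,v;A_0).\]
Let $\cG$ be the set of geodesics $\eta:[-\delta,\delta]\to\C$ with $\eta(0)\in\T$. Let $Y$ be the set of the points $\eta(0)$, for those $\eta\in\cG$ such that $|\eta(t)|>1$ for all $t<0$. For $\theta<1/100$, let $\cU$ be the set of closed discs of radius $\theta$, centered on $\theta\mathbb Z^2$, that meet $\{3/4\leq|u|\leq3/2\}$. We say that scale $0$ is \textbf{good}, with parameters $(\theta,M)$, if:
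\begin{itemize}[label=\textbullet]
\item $\delta\geq1/M$, $w\leq M$, and $D(U,\partial(2U))\geq1/M$ for every $U\in\cU$;
\item every $\eta\in\cG$ meets two discs $U,U'\in\cU$ such that $3U\cup3U'$ lies within distance $2\delta$ of $\eta(0)$, and every geodesic from $3U$ to $3U'$ meets $\eta$.
\end{itemize}
A geodesic between two points within distance $2\delta$ of a given point of $\T$ stays in $A_0$. So all these objects are determined by the field in $A_0$. For the same reason, if $V\supset A_0$, a $V$-geodesic between two such points is a geodesic.

\begin{lemma}\label{good}
The set $Y$ is almost surely finite. The probability that scale $0$ is good can be made arbitrarily close to $1$, by taking $\theta$ small and then $M$ large.
\end{lemma}

\begin{proof}
Let $\eta\in\cG$. By Proposition \ref{confluence}, every geodesic between small enough neighborhoods of $\eta(-\delta/2)$ and $\eta(\delta/2)$ contains the segment $\eta([-\delta/4,\delta/4])$. In particular, so does every $\eta'\in\cG$ close enough to $\eta$. These paths $\eta'$ satisfy the second condition above for all small $\theta$. They contribute at most one point to $Y$, namely the first point of the segment in the closed unit disc. We conclude by compactness of $\cG$.
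\end{proof}

Scale $n$ is good if scale $0$ is good for $h^{(n)}$. This event is supported on $[n,n]$. We write $\delta_n,w_n,\cG_n,Y_n,\cU_n$ for the corresponding objects, in the original coordinates and units. For instance, $w_n\leq M\fc_n$ at a good scale.

\section{Planting a graph}

Let $A'=\{1/2<|u|<1\}$. Let $\cF$ be the countable set of continuous functions with compact support in $A'$ that are piecewise affine on a dyadic triangulation, with rational values at its vertices.

Consider a finite connected graph $\Gamma$ with positive edge weights $\lambda_e$. We assume that it is drawn without crossings in the closed unit disc, and meets $\T$ exactly at its leaves. Let $d$ be any length metric, on a set containing $B(0,2)$, that gives the same lengths as $D$ to the paths in $A_0$.

An \textbf{itinerary} is a finite chain made of distinct edges of $\Gamma$ and of jumps between points of $\{|u|\geq1\}$. An edge $e$ costs $\lambda_e$, and a jump from $u$ to $v$ costs $d(u,v)$. Given $f\in\cF$, we call $|\pi|_f$, computed from $d$, the $f$-length of $\pi$. A path is \textbf{minimizing} if it is simple, and each of its subpaths in $B(0,2)$ has minimal $f$-length among the paths in $B(0,2)$ with the same endpoints.

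\begin{proposition}\label{plant}
Almost surely, the following holds for all $\Gamma$ and $\eps>0$. One can redraw $\Gamma$ with the same leaves and its other points in $A'$, and find $f\in\cF$ and non-trivial arcs $\sigma_e\subset e$, such that for every $d$ as above:
\begin{enumerate}[label=(\alph*)]
\item The $f$-length of a simple path of $\Gamma$ exceeds its weight by at most $\eps$.
\item Let $\pi$ be a minimizing path, each of whose endpoints is an inner vertex of $\Gamma$ or lies outside $B(0,2)$. Then there is an itinerary with the same endpoints and cost at most $|\pi|_f+\eps$, such that $\pi$ contains $\sigma_e$ if $e$ is in the itinerary, and avoids $\sigma_e$ otherwise.
\end{enumerate}
If $5^+$-stars are dense in $A'$, we can also require the following.
\begin{enumerate}[label=(\alph*),start=3]
\item For each vertex $o$ of degree five, there is $t>0$ with this property. For every edge $e$ at $o$, the initial piece of $e$ of $f$-length $t$ is a geodesic for the modified metric, and its endpoint lies on $\pi$ whenever $e$ is in the itinerary of $\pi$.
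\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Drawing the graph.} Redraw $\Gamma$ with polygonal edges in $A'$, transversal to $\T$ at the leaves. In case (c), we first put the vertices of degree five at distinct $5^+$-stars, and surround them by small disjoint discs. Their edges follow five arms until these first leave the discs, and are polygonal outside the discs.

Along each polygonal piece, choose points $u_k$, $k\in\mathbb Z$, that converge geometrically to its two ends. If they are finely spaced, the discs $B(u_k,2|u_k-u_{k+1}|)$ lie in $A'$, and avoid the discs around the stars and those of the other pieces. By \eqref{holder}, we can join consecutive points inside these discs by piecewise geodesic paths with summable lengths. We then extract a simple arc. Each edge is now a simple arc of finite length, and each of its non-trivial subarcs contains a geodesic segment.

\emph{Adjusting the lengths.} Choose small $D$-balls around the vertices, in which $\Gamma$ has total length at most $\eps/4$. On each edge $e$, choose three arcs, called gates. The middle one is $\sigma_e$, and lies away from the balls. The two end gates are close to the ends of $e$, before the edge leaves the corresponding ball. At a star, we let the five end gates contain the points of the five arms at a common small distance $t$.

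For each gate $\sigma$, we require arcs $\sigma\subset\sigma'\subset\sigma''$, each in the interior of the next, with $\sigma''$ in the interior of a geodesic subarc of $e$. The arcs $\sigma''$ are taken disjoint. There is a continuous $g$ with compact support in $A'$, which vanishes on the balls and is constant near each $\sigma''$, such that
\[|\sigma_e|_g=\lambda_e\quad\text{for all $e$},\qquad\sum_e(|e|_g-\lambda_e)\leq\eps/2.\]
Indeed, we can take $\sigma_e''$ barely longer than $\sigma_e$, and $g$ very negative on nearly all the rest of the edge outside the balls.

\emph{Building walls.} For each gate, choose a small open neighborhood $O_\sigma$ of $\sigma'$, whose closure meets $\Gamma$ only in the interior of $\sigma''$. We can assume that the sets $T_\sigma=\sigma''\cup\overline O_\sigma$ are disjoint subsets of $A'$, and that $g$ is constant near each of them. Set
\[X=\Gamma\cup\bigcup_\sigma T_\sigma\cup\{|u|\geq1\},\qquad\psi(u)=D\big(u,X\cup\overline B(0,1/2)\big).\]
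Choose $f_n\in\cF$ such that
\[0\leq f_n-g-(n\psi-1)_+\leq1/n.\]
We take $f_n$ constant on each $T_\sigma$, and zero on the parts of $\Gamma$ that run from a vertex through an end gate. We will show that $f=f_n$ works for large $n$. This is clear for (a).

By chaining \eqref{holder} outside the unit disc, any two points of $\Gamma\cup\T$ are joined in $X\cap A_0$ by a path of $f_n$-length at most some $\Lambda$, independent of $n$. So every excursion in the unit disc of a path $\pi$ as in (b) has $f_n$-length at most $\Lambda$. For small $s$, going from $X$ to distance $2s$ from $X$ costs at least $s\,e^{\xi(ns-1-\|g\|_\infty)}$. Therefore, $\pi$ stays within distance $t_n$ of $X$, where $t_n\to0$ does not depend on $\pi$ or $d$.

Removing the interiors of the arcs $\sigma''$ from $\Gamma\cup\{|u|\geq1\}$ leaves finitely many disjoint closed connected sets, which we call cells. For large $n$, their $t_n$-neighborhoods are disjoint. The path $\pi$ can only move from one of them to another by a \emph{passage}: a subpath in the $t_n$-neighborhood of some $T_\sigma$, whose endpoints are within $o(1)$ of the two ends of $\sigma''$.

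\emph{For large $n$, every passage contains its gate.} Consider any sequence $\pi_n$ of passages near $T_\sigma$. The initial piece of $\pi_n$ of $D$-length $\sqrt{t_n}$ contains a point $u_n$ with $e^{\xi f_n(u_n)}\leq\Lambda/\sqrt{t_n}$. Along a shortest path from $u_n$ to $X$, the function $\psi$ decreases, so this path has $f_n$-length $O(\sqrt{t_n})$. It ends on the edge, close to an end of $\sigma''$. Define $v_n$ in the same way at the other end of $\pi_n$.

By minimality, the part of $\pi_n$ between $u_n$ and $v_n$ has $f_n$-length at most $|\sigma''|_g+o(1)$. Since $f_n\geq g$ and $g$ is constant there, its $D$-length is at most $|\sigma''|+o(1)$. By the uniqueness in Proposition \ref{confluence}, it converges to $\sigma''$. Hence it has a subpath that converges to $\sigma'$. The $D$-geodesics with the same endpoints as this subpath also converge to $\sigma'$. For large $n$, all these paths lie in $O_\sigma$, where $f_n$ is constant. So the subpath is itself a $D$-geodesic, and it contains $\sigma$ by Proposition \ref{confluence}.

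\emph{Conclusion.} As $\pi$ is simple, it passes each gate at most once. So, for each edge $e$, either it passes the three gates consecutively, or it passes none of them and avoids $\sigma_e$. The edges of the first kind, together with a jump for each stay near the unbounded cell, form an itinerary. Such a stay, extended up to the adjacent end gates, lies in $\{f_n\geq0\}$. Its $f_n$-length is thus at least the $d$-distance between its endpoints. Moving these endpoints to the leaves creates a total error of at most $\eps/4$. Since $|\sigma_e|_{f_n}\geq\lambda_e$, we get (b).

Finally, $f_n\geq0$ on the ball around a star, and $f_n=0$ on the initial pieces of its arms. So these pieces remain geodesics. They end in the end gates, which gives (c).
\end{proof}

We say that $f$ \textbf{plants} $\Gamma$. The construction and its conclusion only depend on the lengths of paths in $A_0$.

Fix $\eps$ and a finite list of weighted plane graphs. Given a finite set $\cF_0\subset\cF$ and $M'>0$, we say that scale $n$ is \textbf{flexible} if the following holds for $h^{(n)}$. Every graph of the list, with its leaves placed in $Y$ in any way that respects their cyclic order, is planted by some $f\in\cF_0$. Moreover, the Dirichlet products satisfy $|(h^{(n)},f)_\nabla|\leq M'$ for all $f\in\cF_0$. This event is supported on $[n,n]$. Since $Y$ is finite and $\cF$ is countable, its probability is close to $1$ for large $\cF_0$ and $M'$.

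For a square $S$ of generation $n\geq1$, we write $B_S$ and $\fc_S$ for the corresponding $B_n$ and $\fc_n$, and set $f_S=f((\cdot-z_n)/r_n)$. The Dirichlet energy is scale invariant. So, by the Cameron--Martin theorem, for $f\in\cF_0$ and every event $H\subset\{|(h,f_S)_\nabla|\leq M'\}$,
\begin{equation}\label{CM}
\P(h\in H)\leq C\,\P(h-f_S\in H),
\end{equation}
where $C$ only depends on $\cF_0$ and $M'$.

\section{Proof of Theorems \ref{aligned} and \ref{lqg}}

\subsection{Events that can be destroyed at small scales}

\begin{lemma}\label{destroy}
Let $E$ be a measurable set of metrics. For each square $S$ and $f\in\cF_0$, let $E_{S,f}$ be an event on which $D_h\in E$ and $|(h,f_S)_\nabla|\leq M'$. Assume that:
\begin{enumerate}[label=(\roman*)]
\item almost surely on $\{D_h\in E\}$, the generations for which some $E_{S,f}$ occurs have lower density at least $1/2$;
\item if $h\in E_{S,f}$, then $D_{h+f_S}\notin E$;
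\item if $h-f_S\in E_{S,f}$ and $h-f'_{S'}\in E_{S',f'}$, with $S$ and $S'$ of the same generation, then $2B_S$ meets $2B_{S'}$.
\end{enumerate}
Then $\P(D_h\in E)=0$.
\end{lemma}

\begin{proof}
The assumptions remain true if we replace $E$ by a subset, and restrict the events $E_{S,f}$ accordingly. By inner regularity, we may thus assume that $E$ is closed for local uniform convergence.

Let $H_n$ be the event that $h-f_S\in E_{S,f}$ for some $S$ of generation $n$ and some $f\in\cF_0$. By (ii), we have $D_h\notin E$ on $H_n$. On the other hand, $|D_{h-f_S}-D_h|$ is at most a constant times the $D_h$-diameter of $B_S$, which tends to $0$ uniformly in $S$. If infinitely many $H_n$ occurred, we would therefore get $D_h\in E$. Hence $\P(H_n)\to0$.

By \eqref{CM} and (iii), the sum of $\P(E_{S,f})$ over $f$ and the squares of generation $n$ is at most $C\,\P(H_n)$. It thus tends to $0$, and we conclude by (i) and Fatou's lemma.
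\end{proof}

\subsection{Proof of Theorem \ref{lqg}}

\emph{Reduction to fixed endpoints.} Suppose that $x$ has four distinct arms $\eta_1,\dots,\eta_4$, and that the pairs $12$ and $34$ are aligned. We claim that we may assume that the two pairs alternate around $x$. Otherwise, up to relabelling, the cyclic order is $1,2,3,4$. For small $t$, a geodesic from $\eta_1(t)$ to $\eta_3(t)$ must then meet $\eta_2\cup\eta_4$ at a point $p$ near $x$. If, say, $p\in\eta_2$, its length is at least $(t+D(x,p))+(t-D(x,p))=2t$. So the pair $13$ is aligned. So is the pair $24$, and these two pairs alternate.

We treat this case and the case of hubs together. Let $\cP=\{12,34\}$ in the first case, and $\cP=\{12,13,23\}$ in the second. Choose a rational point $a_l$ close to $\eta_l(t)$, for a small $t$. By Proposition \ref{confluence}, for $ij\in\cP$, the unique geodesic from $a_i$ to $a_j$ passes through $x$ along the arms $i$ and $j$.

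Using translation and scale invariance and a countable union, it is now enough to fix points $a_l$ outside $B(0,2)$, and to show that the following event $E$ has probability $0$. There are $x\in S_0$ and geodesics $\eta_l$ from $a_l$ to $x$, disjoint except at $x$, such that $\eta_i\cup\eta_j$ is the unique geodesic from $a_i$ to $a_j$ for every $ij\in\cP$. In the first case, we also require that the two pairs alternate.

\emph{Notation.} On $E$, consider a good scale $n\geq1$ for the point $x$. We rescale $B_n$ to the unit disc and measure lengths in units of $\fc_n$. Set $\Delta=1/M$ and $\eps=\Delta/100$. Let $y_l\in Y_n$ be the first point of $\eta_l$ in $\overline B_n$. For large $n$, these points have the same cyclic order as the arms. Set
\[\ell_l=D(y_l,x)\in[10\Delta,M],\qquad s_{il}=D(a_i,y_l)+\ell_l-D(a_i,x)\geq0.\]
We write $i\to l$ if $s_{il}<\Delta$, so that $l\to l$ always holds. We write $i\leftrightarrow l$ if $i\to l$ and $l\to i$. For $ij\in\cP$, the triangle inequality gives $s_{il}+s_{jl}\geq2\ell_l$. Therefore,
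\begin{equation}\label{exclusion}
\text{if $ij\in\cP$, we cannot have both $i\to l$ and $j\to l$.}
\end{equation}

We will plant, with precision $\eps$, a graph with leaves $y_l$. The weight of the edge at $y_l$ will be a multiple of $\eps$ within $\eps$ of $\ell_l-\Delta$. Let $D'$ be the modified metric. For $ij\in\cP$, the \emph{rerouted path} follows $\eta_i$ up to $y_i$, then the lightest path of the graph to $y_j$, and then $\eta_j$ back to $a_j$. A path from $a_i$ to $a_j$ is \emph{short} if its $D'$-length is at most $D'(a_i,a_j)+7\eps$. We write $L=D(a_i,a_j)$.

\emph{Crossings.} By \eqref{exclusion}, if $2\leftrightarrow3$ or $1\leftrightarrow4$, then neither $1\leftrightarrow3$ nor $2\leftrightarrow4$. Up to exchanging $3$ and $4$, we may thus assume that neither $2\leftrightarrow3$ nor $1\leftrightarrow4$. We plant the tree with two inner vertices, one adjacent to $y_1,y_3$ and the other to $y_2,y_4$, joined by an edge of weight $\eps$. It is planar because the pairs alternate.

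The rerouted path has $D'$-length at most $L-2\Delta+4\eps$. Let $\pi$ be a minimizing path from $a_i$ to $a_j$. If its itinerary has no edge, then $|\pi|_f\geq L-\eps$. Otherwise, let $y_l$ be the leaf where it first enters the graph, and $y_{l'}$ the leaf where it last exits. Then
\begin{equation}\label{lower}
|\pi|_f\geq L-2\Delta-3\eps+s_{il}+s_{jl'}.
\end{equation}
Applying these bounds to a $D'$-geodesic shows that the rerouted paths are short. They also show that a short minimizing path enters the graph, with $s_{il}+s_{jl'}\leq14\eps$, so that $i\to l$ and $j\to l'$. We claim that
\begin{equation}\label{overlap}
\text{any two short minimizing paths $\pi_{12}$ and $\pi_{34}$ share an arc in $B_n$.}
\end{equation}
Otherwise, their itineraries have no common edge. Then one of them uses exactly the leaves $y_1,y_3$, and the other the leaves $y_2,y_4$. Suppose that $\pi_{12}$ uses $y_1,y_3$. Since \eqref{exclusion} forbids $2\to1$ and $3\to4$, we get $2\leftrightarrow3$. In the other case, we get $1\leftrightarrow4$ in the same way. Both were excluded.

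\emph{Hubs.} We plant a triangle whose edges have weight $20\eps$, with one leaf attached to each vertex. The rerouted paths have $D'$-length at most $L-2\Delta+23\eps$. An itinerary that enters the graph uses at least one edge of the triangle, and each such edge adds $20\eps$ to the bound \eqref{lower}. So the rerouted paths are short. Moreover, a short minimizing path uses exactly one edge of the triangle, and satisfies $i\to l$ and $j\to l'$. By \eqref{exclusion}, this forces $l=i$ and $l'=j$. Proposition \ref{plant}(b) now shows that, for short minimizing paths,
\begin{equation}\label{triangle}
\text{$\pi_{12}$ contains an arc in $B_n$ that is disjoint from $\pi_{13}\cup\pi_{23}$.}
\end{equation}

\emph{Conclusion.} In both cases, the graph belongs to a finite list that only depends on $M$. Let $E_{S,f}$ be the event that $E$ holds with $x\in S$, the scale of $S$ is good and flexible, the points $y_l$ have the cyclic order of the arms, and $f$ plants the graph chosen above. For suitable parameters, assumption (i) of Lemma \ref{destroy} holds by Corollary \ref{most}. Assumption (ii) follows by applying \eqref{overlap} or \eqref{triangle} to $D'$-geodesics.

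Suppose that (iii) fails for $S$ and $S'$, with $\fc_S\leq\fc_{S'}$. Neither modification changes these two numbers, and for both squares the modified metric is $D_h$. The rerouted paths built at $S$ are within $7\eps\fc_S\leq7\eps\fc_{S'}$ of optimal, so they are short at $S'$. They are also minimizing at $S'$: they are simple, their subpaths in $2B_{S'}$ are $D_{h-f_S}$-geodesics, and $f_S$ vanishes there. However, outside $B_S$ they consist of the disjoint arcs of the paths $\eta_l$ from $a_l$ to $y_l$. This contradicts \eqref{overlap} or \eqref{triangle} at $S'$. Lemma \ref{destroy} now gives $\P(D_h\in E)=0$.\qed

\subsection{Proof of Theorem \ref{aligned}}

By Section \ref{sphere}, Theorem \ref{lqg} holds in the Brownian sphere. So the aligned pairs at a point $x$ intersect pairwise and do not form a triangle. Hence they all contain a common arm $\eta_0$.

Suppose that $\eta_0$ is aligned with three other arms. We apply Proposition \ref{confluence}, in its Brownian version \cite[Theorem 1.7]{MQ}. There is a non-empty open set of points $a$, near a point of $\eta_0$, from which three geodesics coincide up to $x$ and then follow these three arms. This set has positive volume, whereas (B1) shows that almost no point $a$ has this property.\qed

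\section{Proof of Theorem \ref{stars}}

From now on, $\gamma=\sqrt{8/3}$, so that $\gamma=4\xi$. By Section \ref{sphere}, it is enough to prove the result for $D_h$. Let $\mu$ be the LQG area measure, let $K=\overline B(0,2)$, and let $d=D(\cdot,\cdot;K)$.

Let $Z$ be the set of points $z$ in the interior of $S_0$ that are joined to five points of $Y_0$ by $K$-geodesics which only meet at $z$. Given $M_0$, let $G$ be the event that $\#Y_0\leq M_0$ and that, for all $x\in B(0,1/10)$,
\[|h_{3/4}(x)|\leq M_0\qquad\text{and}\qquad D\big(\partial B(0,3/5),\partial B(x,3/4)\big)\geq1/M_0.\]
This event is determined by the field in $A_0$, and its probability tends to $1$ as $M_0\to\infty$. Our first goal is to show that $\E[\1_G\#Z]<\infty$.

\subsection{Five geodesics to a typical point}

The next lemma is a variant of a computation in \cite[Section 3]{LG22}.

\begin{lemma}\label{snake}
Let $0<\eps\leq t/8$. Consider the event that there are five geodesics of length $t$ from $x_*$, at distinct positions at some time $\eps'\leq\eps$, whose endpoints are joined to $x_0$ by paths staying at distance at least $t$ from $x_*$. Its $\N_0$-measure is at most $C\eps^4t^{-6}$.
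\end{lemma}

\begin{proof}
By (B1), the five geodesics are simple geodesics from times $s_1,\dots,s_5$. Each of the five cyclic intervals between these times contains a label at most $W_*+\eps$, since otherwise two of the geodesics would agree at time $\eps'$.

As $W_*\leq-t$, there is a negative multiple $y$ of $t/4$ such that $y-t/2\leq W_*\leq y-t/4$. By (B2), no $s_l$ belongs to an excursion below $y$. So the deepest excursion below $y$ has depth in $[t/4,t/2]$, and four other excursions have depth within $\eps$ of it. By (B3) and the Mecke formula, given $\mathcal Z_y$, this has probability at most
\[\mathcal Z_y^5\,e^{-6\mathcal Z_y/t^2}\,\frac{24}{t^2}\Big(\frac{C\eps}{t^3}\Big)^4\leq C'\frac{\eps^4}{t^4}.\]
It remains to multiply by $\N_0(W_*\leq y)$ and to sum over $y$.
\end{proof}

For $x\in B(0,1/10)$, let $\varrho(x)$ be the infimum of the times at which some five $K$-geodesics from $x$ to $\T$ are at distinct positions. Here, a path stays at its endpoint once it has reached it. Define a measure on $B(0,1/10)$ by
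\[\nu_n(dx)=\min\big(\varrho(x)^{-4},10^{12n}\big)\,\mu(dx).\]

\begin{lemma}\label{mass}
For all $n\geq1$, we have $\E[\1_G\,\nu_n(\C)]\leq Cn$, where $C$ depends on $M_0$.
\end{lemma}

\begin{proof}
Let $h^x=h(x+\frac34\,\cdot)-h_{3/4}(x)$. By Girsanov's theorem, for every nonnegative function $F$ of the field in the unit disc,
\[\E\int_{B(0,1/10)}F(h^x)\,e^{-\gamma h_{3/4}(x)}\mu(dx)=C\,\E\big[F(h-\gamma\log|\cdot|)\big].\]
On $G$, lengths for $h$ and for $h^x$ differ by a bounded factor, and the distance from $0$ to $\T$ for $h^x$ exceeds some $t=t(M_0)>0$. If also $\varrho(x)<\eps$, with $\eps$ small, then $h^x$ has five geodesics of length $t$ from $0$ that are at distinct positions at some time at most $C\eps$. They extend to $\T$ without coming closer than $t$ to $0$.

By the description that follows (B4) and by Lemma \ref{snake}, this has probability at most $C\eps^4$ for the field $h-\gamma\log|\cdot|$. Hence $\E[\1_G\,\mu(\varrho<\eps)]\leq C\eps^4$ for all $\eps>0$. We conclude by integrating against $4\eps^{-5}d\eps$ over $[10^{-3n},\infty)$.
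\end{proof}

Since $\xi Q=5/6$ and $\xi^2=1/6$, the Gaussian tail bound gives, for every $z\in S_0$,
\begin{equation}\label{unit}
\P\big(\fc_j<10^{-3n}\text{ for some }j\leq n\big)\leq n10^{-12n}.
\end{equation}

\subsection{Ruling out ties}

Fix $z\in S_0$. Let $\cA(i,j)$ be the event that the annulus $V=\{r_j\leq|u-z|\leq r_i\}$ is crossed by five disjoint $V$-geodesics. It is supported on $[i,j]$, and its probability $q_{j-i}$ only depends on $j-i$. Set
\[\alpha=\min\Big(2,\ \liminf_{n\to\infty}-\frac1n\log_{10}q_n\Big).\]
Let $\cB_n(z)$ be the event that $G$ holds and that there are five disjoint $(K\setminus B(z,r_n))$-geodesics from points of $Y_0$ to $\partial B(z,r_n)$. It implies $\cA(i,j)$ for $1\leq i<j\leq n$.

Let $a\in Y_0$, $1\leq i<j$ and $U\in\cU_i$. Among the paths from $a$ to $\partial B_j$ in $K\setminus B_j$, let $F$ be the infimum of the lengths of those that meet $U$, and $F'$ the infimum for those that avoid $3U$. Given $\kappa>0$, we say that $(a,i,j,U)$ is a \textbf{tie} if
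\[|F-F'|\leq2w_j\qquad\text{and}\qquad w_j\leq\kappa\,D(U,\partial(2U)).\]
Let $\phi_U\geq0$ be a rescaled copy of a fixed smooth function, equal to $1$ on $2U$ and supported in $3U$.

\begin{lemma}\label{tie}
The set of $t\in\mathbb R$ such that $(a,i,j,U)$ is a tie for $h+t\phi_U$ has diameter at most $4\kappa/\xi$.
\end{lemma}

\begin{proof}
The quantities $F'$ and $w_j$ do not depend on $t$. Suppose that there is a tie at $t$ and at $t'>t$. Every path counted in $F$ crosses $2U\setminus U$, so
\[4w_j\geq F(t')-F(t)\geq(e^{\xi(t'-t)}-1)\,w_j/\kappa\geq\xi(t'-t)\,w_j/\kappa.\qedhere\]
\end{proof}

We now group the scales. Let $\beta$ be the inverse of a large integer, and let $m$ be such that $b=\beta m$ is an integer. \textbf{Block} $k\geq0$ consists of the scales $mk+1,\dots,mk+m$. Its outer window consists of the scales $mk+b+1,\dots,mk+2b$, and its inner window of its last $b$ scales.

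For $i<j$, the variable $h_{r_j}(z_j)-h_{r_i}(z_i)$ is a centered Gaussian with variance $\log(r_i/r_j)$. Since $Q^2/2>2$, there is a universal $c\in(0,1/4)$ such that, for all small $\beta$, all $i$ in the outer window and all $j$ in the inner window,
\begin{equation}\label{ratio}
\P(\fc_j>10^{-4cm}\fc_i)\leq10^{-(2+4c)m}.
\end{equation}
We set $\kappa=10^{-3cm}$, and distinguish three types of blocks.
\begin{itemize}[label=\textbullet]
\item A block is \textbf{rough} if one of its windows has no good scale, or if the event in \eqref{ratio} occurs for some $i$ and $j$ in its two windows.
\item It is \textbf{tied} if it is not rough, and there is a tie $(a,i,j,U)$ with $i$ and $j$ in its two windows.
\item Otherwise, it is \textbf{clean}.
\end{itemize}
We always take $m$ so large that $10^{cm}\geq M^2$. Then, for good scales $i$ and $j$ in the outer and inner windows of a clean block,
\begin{equation}\label{small}
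w_j\leq\kappa\,\delta_i\qquad\text{and}\qquad w_j\leq\kappa\,D(U,\partial(2U))\quad\text{for all }U\in\cU_i.
\end{equation}

\begin{proposition}\label{blocks}
For all $\tau\in(0,1)$ and $M_0$, one can choose $\beta$, $(\theta,M)$ and $m$ so that, for all $z$, $N$ and $n>mN$,
\[\P\big(\cB_n(z),\text{ and at least $\tau N$ of the first $N$ blocks are not clean}\big)\leq10^{-(\alpha+c\tau)mN}.\]
\end{proposition}

\begin{proof}
Take $\beta$ small, with $9\beta\leq c\tau$. Then choose $(\theta,M)$ so that a scale fails to be good with probability at most $10^{-15/\beta}$. By Lemma \ref{product}, a window has no good scale with probability at most $10^{-3m}$. For large $m$, we therefore have
\[\P(\text{block $k$ is rough})\leq10^{-(2+2c)m},\qquad q_{m-2b-1}\leq10^{-(\alpha-5\beta)m},\qquad1/p_b\geq1-\beta.\]

Fix the types of the first $N$ blocks, with $N_1$ rough and $N_2$ tied blocks. Let $H$ be the event that $G$ holds, that the $N_1$ prescribed blocks are rough, and that $\cA(mk+2b+1,mk+m)$ holds for every other block $k$. The events attached to the blocks are supported on intervals at mutual distance at least $b$. So Lemma \ref{product} gives
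\[\P(H)\leq10^{-(\alpha-8\beta)mN-2cmN_1}.\]

For each tied block, fix $i$, $j$, $U$ and the rank of $a$ in an enumeration of $Y_0$. There are at most $Cm^2$ choices per block, where $C$ depends on $\theta$ and $M_0$. The corresponding functions $\phi_U$ have disjoint supports. So we can write $h=h^\perp+\sum t_U\phi_U$, where the $t_U$ are independent Gaussian variables with a universal variance, independent of $h^\perp$.

The event $H$ and the set $Y_0$ do not depend on the $t_U$, since they are determined away from these supports. The tie in a given block does not depend on the coefficients of later blocks. We can thus integrate the coefficients one at a time, starting from the last block. By Lemma \ref{tie}, each integration gives a factor at most $C\kappa$.

For large $m$, each tied block therefore contributes a factor at most $C'm^2\kappa\leq10^{-2cm}$. Summing over the types with $N_1+N_2\geq\tau N$, we obtain the bound $3^N10^{-(\alpha-8\beta+2c\tau)mN}$. This proves the result once $10^{\beta m}\geq3$.
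\end{proof}

\subsection{Geodesics across a clean block}

The next lemma shows that a clean block passes the five arms on to nearby points. It also shows that using the wrong arm has a definite cost. We write $n_k=mk+1$ for the first scale of block $k$.

\begin{lemma}\label{clean}
Suppose that block $k$ is clean for $z$, and let $i<j$ be good scales in its two windows.
\begin{enumerate}[label=(\alph*)]
\item If $\cB_n(z)$ holds for some $n>mk+m$, then $\varrho(x)\leq\sup_{p\in A_i}d(x,p)$ for every $x\in B_j$.
\item Suppose that $z\in Z$, with $K$-geodesics $\eta_l$ from $a_l\in Y_0$ to $z$ as in the definition of $Z$. Let $y_l$ be the first point of $\eta_l$ in $\overline B_{n_k}$. Then, for $l'\neq l$,
\[d(a_l,y_{l'})+d(y_{l'},z)\geq d(a_l,z)+w_j.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\in Y_0$ and $F_0=d(a,\partial B_j)$. Let $\pi$ be a $V$-geodesic from $a$, stopped when it first hits $\partial B_j$, where $(K\setminus B_j)\cup A_j\subset V\subset K$. Then $|\pi|\leq F_0+w_j$. Let $\pi'$ be a path from $a$ to $\partial B_j$ in $K\setminus B_j$, of length at most $F_0+2w_j$, that contains some $\eta\in\cG_i$.

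We claim that $\pi$ meets $\eta$. Otherwise, since scale $i$ is good, there is $U\in\cU_i$ such that $\eta$ meets $U$ and $\pi$ avoids $3U$. Then $F$ and $F'$ both lie in $[F_0,F_0+2w_j]$. By \eqref{small}, this is a tie, which is excluded.

(a) Let $\eta_l$ be the five paths given by $\cB_n(z)$, and let $\pi_l$ be a $K$-geodesic from the starting point of $\eta_l$ to $x$. By the claim, $\pi_l$ and $\eta_l$ meet at a point $p_l\in A_i$ before either of them hits $\partial B_j$. The part of $\eta_l$ before $p_l$ is not longer than that of $\pi_l$, because the latter avoids $B(z,r_n)$. So we may assume that $\pi_l$ follows $\eta_l$ up to $p_l$. The five reversed paths are then at distinct positions at time $\max_ld(x,p_l)$.

(b) Suppose that the inequality fails. Let $\pi'$ follow a $K$-geodesic from $a_l$ to $y_{l'}$, and then $\eta_{l'}$ up to its first point $u$ on $\partial B_j$. With $a=a_l$, we have
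\[|\pi'|\leq d(a_l,z)+w_j-d(u,z)\leq d(a_l,u)+w_j\leq F_0+2w_j.\]
The first part of $\pi'$ avoids $\overline B_j$. Otherwise, $\pi'$ would cross $A_i$ twice after hitting $\overline B_j$, and have length at least $F_0+2\delta_i$, contrary to \eqref{small}. The second part of $\pi'$ contains an element of $\cG_i$. By the claim, $\eta_l$ meets $\eta_{l'}$ in $A_i$, which is impossible.
\end{proof}

Given $M_1\geq1$, we say that block $k$ is \textbf{regular} if:
\begin{itemize}[label=\textbullet]
\item $\mu(A_j\cap B_j)\geq\fc_{n_k}^4/M_1$ and $w_j\geq\fc_{n_k}/M_1$, for every scale $j$ of the block;
\item any two points of the annuli $A_j$ of the block are joined in $A_{n_k,mk+m}$ by a path of length at most $M_1\fc_{n_k}$.
\end{itemize}
Because $\gamma=4\xi$, this event is supported on the block. For fixed $m$, its probability tends to $1$ as $M_1\to\infty$, uniformly in $k$ and $z$. Suppose that the block in Lemma \ref{clean}(a) is regular and that $\fc_{n_k}\geq10^{-3n}$. Then
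\begin{equation}\label{unitmass}
\nu_n(A_j\cap B_j)\geq M_1^{-5}.
\end{equation}

\subsection{There are finitely many macroscopic stars}

\begin{proposition}\label{exponent}
We have $\alpha=2$.
\end{proposition}

\begin{proof}
Suppose that $\alpha<2$. Choose $\tau$ so small that $\alpha'=\alpha+c\tau<2(1-2\tau)$, and then $\zeta\in(0,1)$ such that $(1-\zeta)\alpha'>\alpha$. By Lemma \ref{product}, we can choose $M_0$ so that, for large $n$, with probability at least $1-10^{-3n}$, the event $G$ holds for some $h^{(i)}$ with $1\leq i\leq\zeta n$. Choose the parameters of Proposition \ref{blocks} for $\tau$ and $M_0$. Finally, choose $M_1$ so that Corollary \ref{most} applies to the blocks that are not regular.

Let $N=\lfloor(n-1)/m\rfloor$. We combine Proposition \ref{blocks}, Corollary \ref{most} and \eqref{unit}. Outside an event of probability at most $C10^{-\alpha'n}$, the event $\cB_n(z)$ implies that \eqref{unitmass} holds in all but at most $2\tau N$ of the first $N$ blocks. In particular,
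\[\nu_n\big(B(z,C10^{-(1-2\tau)n})\big)\geq M_1^{-5}.\]
Let $\bar q_n$ be the average of $\P(\cB_n(z))$ over $z\in S_0$. By Fubini's theorem and Lemma \ref{mass},
\[\bar q_n\leq C10^{-\alpha'n}+Cn10^{-2(1-2\tau)n}\leq C10^{-\alpha'n}.\]

Now suppose that $\cA(0,n)$ holds, and that $G$ holds for $h^{(i)}$. Follow each of the five crossings inwards. After its last visit to $\partial(2B_i)$, it first hits $\overline B_i$ at a point of $Y_i$. The parts of the crossings after these points show that $\cB_{n-i}((z-z_i)/r_i)$ holds for $h^{(i)}$. If $z$ is uniform in $S_0$, then so is $(z-z_i)/r_i$. Therefore,
\[q_n\leq10^{-3n}+\sum_{1\leq i\leq\zeta n}\bar q_{n-i}\leq Cn10^{-(1-\zeta)\alpha'n}.\]
This contradicts the definition of $\alpha$.
\end{proof}

\begin{proposition}\label{finite}
For every $M_0$, we have $\E[\1_G\#Z]<\infty$. Moreover, the parameters can be chosen so that, almost surely on $G$, for all large $N$ and all $z\in Z$, at least $3N/4$ of the first $N$ blocks are clean and regular.
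\end{proposition}

\begin{proof}
Take $\tau=1/8$ and $n=mN+1$. On $G$, if $z\in Z$, then $\cB_n(z_n)$ holds, and the first $N$ blocks are the same for $z$ and $z_n$. There are $10^{2n}$ possible points $z_n$. Since $\alpha=2$, the second claim follows from Proposition \ref{blocks}, Corollary \ref{most} and the Borel--Cantelli lemma.

In the same way, \eqref{unit} shows that for large $N$, we have $\fc_j\geq10^{-3n}$ for all $z$ and all $j\leq n$. So \eqref{unitmass} holds in each of these clean and regular blocks. The annuli $A_j$ around a given point are disjoint, and the small annuli around finitely many distinct points are disjoint too. Hence, on $G$,
\[\liminf_{N\to\infty}\frac{\nu_{mN+1}(\C)}N\geq\frac34M_1^{-5}\,\#Z.\]
We conclude by Fatou's lemma and Lemma \ref{mass}.
\end{proof}

\subsection{Splitting a star in two}

\begin{proof}[Proof of Theorem \ref{stars}]
Suppose that a $5^+$-star exists with probability $p>0$. By translation and scale invariance, all discs contain one with the same probability. Letting the radius tend to infinity, we see that this probability is $p$. So the $5^+$-stars are almost surely dense as soon as there is one. Lemma \ref{product}, applied in $A_0$ and $A_g$, gives $p\leq p^{2/p_g}$ for all $g$. Hence $p=1$, and Proposition \ref{plant}(c) is available.

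After a rational translation and dilation, a $5^+$-star lies in the interior of $S_0$ and has five disjoint geodesics to $\partial K$. We stop them when they first hit $\partial K$. Followed backwards, they first hit $\T$ at points of $Y_0$. We can thus fix $M_0$ such that
\begin{equation}\label{positive}
\P(G,\ Z\neq\varnothing)>0.
\end{equation}
Fix the other parameters as in Proposition \ref{finite}, and set $s=1/M_1$.

\emph{The graph.} Let $v_1,\dots,v_5$ be the vertices of a regular pentagon of circumradius $1$. Choose two distinct points $o_1,o_2$ within distance $s/20$ of its center, so that no three of these seven points are collinear. The ten segments from $o_1$ and $o_2$ to the points $v_l$ form a plane graph, with a vertex at each crossing. We weight its edges by their Euclidean lengths. Choose $\eps<s/10$ such that, for $o\in\{o_1,o_2\}$, every path of this graph from $o$ to $v_l$ other than the segment is longer than it by at least $3\eps$.

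We attach a leaf to each $v_l$, by an edge whose weight $\lambda_l$ is a multiple of $s/20$ in $[M_1,5M_1]$. This gives a finite list of weighted graphs, which we use to define flexible scales. By Proposition \ref{finite} and Corollary \ref{most}, we can choose $\cF_0$ and $M'$ so that the following holds almost surely on $G$. For all large $N$ and all $z\in Z$, at least $N/2$ of the first $N$ blocks are clean, regular, and have a flexible first scale.

\emph{The surgery.} Consider such a block $k$, large enough that $B_{n_k}$ lies in the interior of $S_0$. Let $S$ be the square of generation $n_k$ that contains $z$, and measure lengths in units of $\fc_S$. We use the notation of Lemma \ref{clean}(b), with the points $y_l\in Y_{n_k}$ labelled in cyclic order, and set $\ell_l=d(y_l,z)$. By regularity and that lemma, for $l'\neq l$,
\begin{equation}\label{margin}
d(y_l,y_{l'})\leq M_1\qquad\text{and}\qquad\ell_{l'}+d(y_{l'},a_l)\geq\ell_l+d(y_l,a_l)+s.
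\end{equation}
Choose $\lambda_l$ within $s/20$ of $3M_1+\ell_l-\ell_1$, and let $f\in\cF_0$ plant the corresponding graph, with leaves $y_l$. We claim that $o_1$ and $o_2$, in their new positions, both belong to $Z$ for the field $h+f_S$. Note that adding $f_S$ changes neither $Y_0$ nor the event $G$.

Let $o\in\{o_1,o_2\}$, and let $W_l$ be the weight of the direct path from $o$ to $y_l$. Then $W_l-\ell_l$ is within $s/10$ of a number that does not depend on $l$. Let $\pi$ be any $K$-geodesic from $o$ to $a_l$ for the modified metric. We compare it with the direct path followed by the part of $\eta_l$ between $y_l$ and $a_l$. This shows that its itinerary costs at most
\[W_l+d(y_l,a_l)+2\eps.\]
Let $y_{l'}$ be the first leaf of this itinerary. The rest of the itinerary costs at least $d(y_{l'},a_l)$, since going through the graph from one leaf to another costs at least $2M_1$. If $l'\neq l$, then \eqref{margin} shows that the total cost is at least $W_l+d(y_l,a_l)+4s/5$, which is too much. So $l'=l$. By the choice of $\eps$, the itinerary starts with the direct path.

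By Proposition \ref{plant}(c), every such $\pi$ is, at time $t$, at the endpoint $p_l$ of the initial piece of the $l$-th edge at $o$. We may choose it to start with this piece. The five geodesics obtained in this way are disjoint up to time $t$, except at $o$. If two of them met later, switching from one to the other would give a geodesic from $o$ to some $a_l$ that is not at $p_l$ at time $t$. This proves the claim.

\emph{The contradiction.} Let $J_S$ be the event that $G$ holds and $B_S$ contains two points of $Z$. Let $H_k$ be the event that $h+f_S\in J_S$ and $|(h,f_S)_\nabla|\leq M'$, for some $S$ of generation $n_k$ and some $f\in\cF_0$. By the claim, \eqref{positive} and Fatou's lemma,
\begin{equation}\label{often}
\liminf_{N\to\infty}\frac1N\sum_{k<N}\P(H_k)\geq\frac12\,\P(G,\ Z\neq\varnothing)>0.
\end{equation}
On the other hand, the discs $B_S$ of a given generation have bounded overlap. So \eqref{CM} gives
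\[\P(H_k)\leq C\sum_S\P(J_S)\leq C'\,\E\Big[\1_G\,\#\{z\in Z:0<|z-z'|<2r_{n_k}\text{ for some }z'\in Z\}\Big].\]
By Proposition \ref{finite} and dominated convergence, the right-hand side tends to $0$. This contradicts \eqref{often}, so there is no $5^+$-star.
\end{proof}

\end{document}
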